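\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\KK}{\mathrm K}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
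\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\la}{\lambda}
\newcommand{\ul}{{\underline\lambda}}
\newcommand{\um}{{\underline\mu}}
\newcommand{\wt}{\widetilde}

\title{Knot homology via windows on the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an action of framed tangles on the derived categories of coherent sheaves on the minuscule convolution varieties of any simply-laced group, and show that it categorifies the Reshetikhin--Turaev functor. This carries out in types $D$ and $E$ a programme of Cautis and Kamnitzer. The crossing is an explicit Cohen--Macaulay sheaf on the graph of a flop, and the tangle relations are forced by a grade restriction rule at the torus fixed points.
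\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply-laced complex group and $\Gr$ the affine Grassmannian of its adjoint form. A sequence $\ul=(\la_1,\dots,\la_r)$ of minuscule weights determines a smooth projective \textit{convolution variety}
\[
X_{\ul}=\Gr^{\la_1}\,\wt\times\,\cdots\,\wt\times\,\Gr^{\la_r}\longrightarrow\Gr .
\]
By the geometric Satake equivalence, its cohomology is the tensor product of the corresponding representations. Exchanging two factors gives a second resolution of the same Schubert variety,
\begin{equation}\label{eq:flop}
X_{\la,\mu}\longrightarrow\overline{\Gr}{}^{\la+\mu}\longleftarrow X_{\mu,\la}.
\end{equation}
Transversally to each orbit, the two sides are the cotangent bundles of a pair of opposite flag varieties. Stratified Mukai flops of types $A$, $D$ and $E_6$ all occur in this way.

In \cite[\S1.2]{CK08b}, Cautis and Kamnitzer proposed that the categories $\Db_{\bC^\times}(X_\ul)$ categorify the Reshetikhin--Turaev invariants of tangles with minuscule colours. Cups and caps have evident correspondences. The difficulty is to find an equivalence for (\ref{eq:flop}) and to prove the Reidemeister moves. They did this for $\fsl(2)$ and for the vector representation of $\fsl(N)$ \cite{CK08a,CK08b}. The remaining minuscule weights of type $A$ led to the theory of geometric categorical $\fsl(2)$ actions \cite{CKL10,CKL13,CK12,Cau15}, in which the crossing is a Rickard complex. That method depends on skew Howe duality for general linear groups, and to our knowledge the problem has remained open in types $D$ and $E$.

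The closest result in those types is due to Webster. He categorified the Reshetikhin--Turaev invariants algebraically in \cite{Web17}. Following a proposal of Aganagi\'c \cite{Aga}, he then constructed a tangle action on resolved transversal slices of type $ADE$ \cite{Web22}. These slices are locally closed symplectic subvarieties of $X_\ul$. His functors are given by bimodules over cylindrical KLRW algebras, and are transported to the slices by tilting bundles. They are not defined on $X_\ul$ itself.

Our starting point is the theorem of Tseu \cite{Tse} that the Rickard complex for the cotangent bundle of a Grassmannian is a window equivalence. His proof recognizes the kernel from a bound on its weights. We use a weight bound as a substitute for the Rickard complex. No GIT presentation is needed, since the bound is imposed at the fixed points of a maximal torus of $G$.

Write $V_\ul$ for the tensor product of the minuscule representations $V_{\la_i}$ of $U_q(\fg)$. The main result (Theorem~\ref{thm:main}) is the following.

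\begin{introthm}
Let $G$ be simply-laced. To every framed oriented tangle $\tau$ from $\ul$ to $\um$, coloured by minuscule weights, one can attach an integral functor $\Psi(\tau)$, compatibly with composition. Its isomorphism class is an isotopy invariant. There are isomorphisms $\KK_{\bC^\times}(X_\ul)\cong V_\ul$ for which the diagram
\[
\begin{tikzcd}[column sep=large]
\Db_{\bC^\times}(X_\ul)\arrow[r,"\Psi(\tau)"]\arrow[d] & \Db_{\bC^\times}(X_\um)\arrow[d]\\
V_\ul\arrow[r,"\pm\RT(\tau)"] & V_\um
\end{tikzcd}
\]
commutes, where $\RT$ is the Reshetikhin--Turaev functor.
\end{introthm}

The crossing is given by one formula in all types. Separating the two points of modification deforms (\ref{eq:flop}) over a line with coordinate $s$. Let $\Gamma$ be the closure of the graph of the resulting birational map. Its central fibre has one component $Z_\nu$ for each orbit $\Gr^\nu\subset\overline{\Gr}{}^{\la+\mu}$. Up to a grading shift, the kernels of the two crossings are
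\[
\cO_\Gamma\Bigl(\sum_\nu\frac{d_\nu+m\,j_\nu}{2}\,Z_\nu\Bigr)\Big|_{s=0},\qquad
d_\nu=(\rho,\la+\mu-\nu),\quad j_\nu=\frac{|\la+\mu|^2-|\nu|^2}{2},
\]
for two explicit integers $m$. These are $m=\pm1$ when $\la=\mu$.

In \S\ref{sec:prelim} we describe the local geometry of (\ref{eq:flop}) and recall a localization estimate. The kernels are defined in \S\ref{sec:graph} and \S\ref{sec:kernels}, and the results are stated in \S\ref{sec:main}. In \S\ref{sec:rule} we introduce the grade restriction rule. A kernel obeying it has a matrix of leading terms, and these matrices multiply under convolution. The central step is Theorem~\ref{thm:unique}, which says that under a parity condition the leading terms determine the kernel. It is proved by working relative to the stack of bundles on $\bP^1$. The Reidemeister moves then become identities between monomials. The last two subsections check the rule for the crossing and identify its leading terms with the $R$-matrix.

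Several ideas are borrowed. The localization estimate is that of Teleman and Halpern-Leistner \cite{Tel,HL}. The weight condition, and the use of such conditions to prove identities, come from the $K$-theoretic stable envelopes of Maulik and Okounkov \cite{Oko}. Categorical stable envelopes have been proposed by Halpern-Leistner, Maulik and Okounkov, and cohomological ones on slices were studied in \cite{Dan}. Our local model for the crossing is a deformation of the Hodge module kernel of Cautis, Dodd and Kamnitzer \cite[\S10]{CDK}. The weight computations on a log resolution follow those for motivic Chern classes in \cite{FRW,KW}. We do not compare our link homology with Webster's, and we do not treat cobordisms.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$. Pullbacks, pushforwards, duals and fibres $\cF|_y$ are taken in the derived sense.

\subsection{Convolution varieties}\label{sec:conv}
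Take $G$ simply connected, with maximal torus $T$, Weyl group $W$, roots $\Phi$, root lattice $Q$, weight lattice $\Lambda$ and Coxeter number $h$. The invariant form with $(\alpha,\alpha)=2$ identifies $\Lambda$ with the cocharacter lattice of $\Gad$. For $\la$ minuscule and $\nu\in W\la$, put
\[
\Phi_\nu=\{\alpha\in\Phi\mid(\alpha,\nu)=1\},\qquad n_\la=\#\Phi_\nu,\qquad \la^*=-w_0\la .
\]
We have $\sum_{\alpha\in\Phi_\nu}\alpha=h\nu$, and $W\la$ is the set of shortest vectors in $\la+Q$.

Let $\Gr=\Gad((t))/\Gad[[t]]$; see \cite{Zhu} for background. The variety $X_\ul$ consists of the sequences $(x_0,\dots,x_r)$ in $\Gr$ such that $x_0=t^0$ and $(x_{i-1},x_i)$ is in relative position $\la_i$. It is an iterated bundle of flag varieties, and $x_r$ defines its map to $\Gr$.

Let $\delta$ be the character of loop rotation and $q=e^{\delta/2}$. Rational powers of $q$ will occur, with denominators bounded in terms of $G$. We let $\bC^\times$ be a finite cover of the loop rotation group on which they are defined, and $A$ its representation ring. Put $\bT=T\times\bC^\times$. Sheaves are $\bT$-equivariant unless we say otherwise, and $q^a\cF$ denotes a twist by a character.

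The $T$-fixed points of $X_\ul$ are the sequences $p=(\nu_1,\dots,\nu_r)$ with $\nu_i\in W\la_i$, where $x_i=t^{\nu_1+\dots+\nu_i}$. With $\nu_{<i}=\nu_1+\dots+\nu_{i-1}$, the tangent weights at $p$ are
\begin{equation}\label{eq:tangent}
\alpha+(\alpha,\nu_{<i})\delta,\qquad 1\le i\le r,\quad\alpha\in\Phi_{\nu_i}.
\end{equation}
The ample generator $\cO(1)$ on each component of $\Gr$ has a linearization of weight $\nu+\frac12(\nu,\nu)\delta$ at $t^\nu$. Hence the line bundle
\[
\cL_i=q^{-(\la_i,\la_i)}\,x_i^*\cO(1)\otimes x_{i-1}^*\cO(-1)
\]
has weight $\nu_i+(\nu_i,\nu_{<i})\delta$ at $p$.

\subsection{Transversal slices}\label{sec:slices}
Let $X=X_{\la,\mu}$ and $X'=X_{\mu,\la}$. We write their fixed points as
\[
p=(\nu_1,\nu_2),\qquad p'=(\nu_2',\nu_1'),\qquad \nu_1,\nu_1'\in W\la,\quad\nu_2,\nu_2'\in W\mu,
\]
and put $\bar p=(\nu_2,\nu_1)\in X'$.

The Beilinson--Drinfeld deformations $\wt X,\wt X'\to\bA^1$ are obtained by moving the modification of type $\la$ to $t=s$. In terms of the thick Grassmannian $\Gad((t^{-1}))/\Gad[t]$ of \cite{Kas}, their points $(x_1,x_2)$ are respectively
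\[
\bigl(g_1(t-s)^\la,\ g_1(t-s)^\la g_2t^\mu\bigr),\qquad\bigl(g_1t^\mu,\ g_1t^\mu g_2(t-s)^\la\bigr),\qquad g_1,g_2\in G .
\]
Both families are smooth and projective, with an action of $\Gad[t]\rtimes\bC^\times$. Over $s\ne0$, equality of the endpoints $x_2$ identifies them with each other and with $\Gr^\la\times\Gr^\mu\times(\bA^1\smallsetminus0)$.

Fix $p$ and put $\nu=\nu_1+\nu_2$. Let $G_1\subset G[[t^{-1}]]$ be the first congruence subgroup. The group $U=t^\nu G_1t^{-\nu}$ has a free open orbit through $t^\nu$. It factors uniquely as $U=U_1U_2$, where $U_2=U\cap G_1$ and $U_1=U\cap G[t]$. The Lie algebra of $U_1$ is spanned by the $\fg_\alpha t^k$ with $0\le k<(\alpha,\nu)$. Since $U_1$ acts on both families, the preimages of $Ut^\nu$ are products
\begin{equation}\label{eq:chart}
U_1\times\wt S\subset\wt X,\qquad U_1\times\wt S'\subset\wt X',
\end{equation}
where $\wt S,\wt S'$ are the preimages of $U_2t^\nu$. The coefficient of $t^{-1}$ in $U_2$ defines maps $\xi:\wt S\to\fg$ and $\xi':\wt S'\to\fg$.

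Let $L\subset G$ be the centralizer of $\nu$, and $\fl=\fl_{-1}\oplus\fl_0\oplus\fl_1$ the grading of its Lie algebra by $\nu_1$. Let $P,P'\subset L$ have Lie algebras $\fl_{\le0},\fl_{\ge0}$. Set
\[
F=L/P,\qquad F'=L/P',\qquad M=F\times F',\qquad d_\nu=\dim F,
\]
and let $M^\circ\subset M$ be the open $L$-orbit of opposite pairs.

\begin{lem}\label{lem:slice}
There are $L$-equivariant isomorphisms
\[
\wt S\cong L\times_P\{(s,\xi)\mid\xi+s\nu_1\in\fl_{-1}\},\qquad
\wt S'\cong L\times_{P'}\{(s,\xi')\mid\xi'+s\nu_1\in\fl_{1}\}.
\]
Loop rotation scales the fibres of these vector bundles with weight $-\delta$. Over $s\neq0$, the identification of $\wt S$ with $\wt S'$ is given by $\xi=\xi'$.
\end{lem}

\begin{proof}
By (\ref{eq:chart}), $\wt S$ is smooth and irreducible. Comparing (\ref{eq:tangent}) with the weights of $U_1$ gives $\dim\wt S=2d_\nu+1$. For $y\in\fl_{-1}$, the point
\[
x_1=(t-s)^{\nu_1},\qquad x_2=(t-s)^{\nu_1}e^yt^{\nu_2}=e^{y/(t-s)}(1-s/t)^{\nu_1}t^\nu
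\]
lies in $\wt S$ and has $\xi=y-s\nu_1$. The set of these points is $P$-stable: the Levi factor acts linearly, and $e^{y'}$ sends $y$ to $y-sy'$. We obtain a map from the vector bundle to $\wt S$. It is a closed embedding, since its composite with $(s,x_1,\xi)$ is one. By dimension it is an isomorphism. For $\wt S'$, use $t^{\nu_2}e^y(t-s)^{\nu_1}$ with $y\in\fl_1$. Finally, for $s\ne0$ both fibres are the $L$-orbit of the point with $x_2=(1-s/t)^{\nu_1}t^\nu$.
\end{proof}

In particular, the central fibres of the slices are $T^*F$ and $T^*F'$, and the fibres of $X$ and $X'$ over $t^\nu$ are $F$ and $F'$. When $F$ is not a point, it has Picard rank one. It appears in the following table, together with its Fano index $h_F$.
\begin{center}
\begin{tabular}{llll}
$G$ & $(\la,\mu)$ & $F$ & $h_F$\\ \hline
$A_{N-1}$ & $(\omega_k,\omega_l)$ & Grassmannian $G(k-a,k+l-2a)$ & $k+l-2a$\\
$D_N$ & two vectors & $\bP^1$, $Q^{2N-2}$ & $2,\ 2N-2$\\
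 & vector and half-spin & $\bP^{N-1}$ & $N$\\
 & two half-spins & spinor variety of $D_j$ & $2j-2$\\
$E_6$ & $\mu=\la$ & $\bP^1$, $Q^8$ & $2,\ 8$\\
 & $\mu=\la^*$ & $\bP^5$, $E_6/P_1$ & $6,\ 12$\\
$E_7$ & $\mu=\la$ & $\bP^1$, $Q^{10}$, $E_7/P_7$ & $2,\ 10,\ 18$
\end{tabular}
\end{center}
Here $Q^n$ is the $n$-dimensional quadric. Define $\kappa(\omega_k)=k$ in type $A$, $\kappa=N$ on the half-spin weights of $D_N$, and $\kappa=0$ in all other cases. The table shows that
\begin{equation}\label{eq:parity}
h_F\equiv\kappa(\la)+\kappa(\mu)\pmod 2 .
\end{equation}
The case $\nu=0$ gives $h\equiv\kappa(\la)+\kappa(\la^*)$.

\subsection{Weights and localization}\label{sec:loc}
An \textit{order} is an injective $\bQ$-linear map $\gamma:\Lambda_\bQ\to\mathbb R$. We use it to compare $T$-weights, and write $\rho_\gamma$ for the half-sum of the positive roots. For a complex $V$ of $\bT$-modules, $V\le\chi$ means that all $T$-weights of its cohomology are at most $\chi$. The weight space $V_\chi$ is a complex of $\bC^\times$-modules. For a module $V$ without the weight zero, let $V^\pm$ be its positive and negative parts. We identify a determinant with its weight and put
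\[
|V|=\det V^+-\det V^- .
\]
If $y$ is an isolated $T$-fixed point of a smooth $\bT$-variety $Y$, define
\[
\loc_y\cF=\cF|_y\otimes\det T_y^-Y\,[-\dim T_y^-Y].
\]
We add a superscript $\gamma$ when the order varies.

\begin{lem}[cf.\ \cite{Tel,HL}]\label{lem:loc}
Let $f:Y\to Y'$ be a morphism of smooth quasi-projective $\bT$-varieties, and let $\cF\in\Db_\bT(Y)$ have support proper over $Y'$. Let $y'$ be an isolated $T$-fixed point, and suppose that the fixed points $y_j$ of $\operatorname{supp}\cF\cap f^{-1}(y')$ are isolated in $Y^T$. If $\loc_{y_j}\cF\le\chi$ for all $j$, then $\loc_{y'}f_*\cF\le\chi$, and $(\loc_{y'}f_*\cF)_\chi$ has a finite filtration with pieces $(\loc_{y_j}\cF)_\chi$.

When $Y'$ is a point, this filtration is natural among such complexes supported on a given proper subset.
\end{lem}

\begin{proof}
Suppose first that $Y'$ is a point. Choose a generic cocharacter with the same signs as $\gamma$ on all the tangent weights at the $y_j$. Its attracting cells $i_j:Y_j\to Y$ cover the support. Ordering them by the weights of an ample line bundle filters $R\Gamma(\cF)$ by the local cohomologies $R\Gamma_{Y_j}(\cF)$. If $N$ is the normal bundle of $Y_j$, then $R\Gamma_{Y_j}(\cF)$ is in turn filtered by
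\[
R\Gamma\bigl(Y_j,\ \cF|_{Y_j}\otimes\det N\otimes\operatorname{Sym}^kN\bigr)[-\operatorname{rk}N],\qquad k\ge0 .
\]
The cell is an affine space. Both $N|_{y_j}=T^-_{y_j}Y$ and the maximal ideal of $y_j$ in $\cO(Y_j)$ have negative weights. Hence the natural maps
\[
R\Gamma_{Y_j}(\cF)\longleftarrow R\Gamma(Y_j,i_j^!\cF)\longrightarrow\loc_{y_j}\cF
\]
are isomorphisms in all weights $\ge\chi$.

In general, apply this to $\cF\otimes f^*\cO_{y'}$. The fibre of $f^*\cO_{y'}$ at $y_j$ is the Koszul algebra on $T^*_{y'}Y'$, whose top weight space is inverse to $\det T^-_{y'}Y'[-\dim T^-_{y'}Y']$.
\end{proof}

If $f$ is also injective on the support, then $\loc_y\cF$ and $\loc_{f(y)}f_*\cF$ have the same top weight space. We will therefore compute top weight spaces in whichever smooth ambient variety is convenient.

\section{The tangle action}

\subsection{The graph of the flop}\label{sec:graph}
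Keep the notation of \S\ref{sec:slices}. Let $\Gamma\subset\wt X\times_{\bA^1}\wt X'$ be the closure of the graph of the identification over $s\ne0$. Its central fibre is a closed subscheme of $X\times_\Gr X'$. The part of this fibre product over the orbit of $t^\nu$ is a bundle with fibre $M$, so it is irreducible of dimension $\dim U_1+2d_\nu=\dim X$. Denote its closure by $Z_\nu$, and put
\[
j_\nu=(\la,\mu)-(\nu_1,\nu_2)\in\bZ .
\]
Sums over $\nu$ are taken over the dominant weights of $V_\la\otimes V_\mu$. The line bundles $\cL_1$ on $X$ and $\cL_1'$ on $X'$ extend to the families, being pulled back from $\Gr^\la$ and $\Gr^\mu$.

\begin{lem}\label{lem:graph}
The variety $\Gamma$ is regular in codimension one, and $\operatorname{div}(s)=\sum Z_\nu$. On its regular locus there are non-equivariant isomorphisms
\[
\omega_\Gamma\otimes\omega_{\wt X}^{-1}\cong\cO\Bigl(\sum d_\nu Z_\nu\Bigr),\qquad
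(\cL_1\otimes\cL_1')^h\otimes\omega_{\wt X}\cong\cO\Bigl(-h\sum j_\nu Z_\nu\Bigr).
\]
\end{lem}

\begin{proof}
Over the point $(p,\bar p)\in M^\circ$, the equation $\xi=\xi'$ forces $\xi=-s\nu_1$. By Lemma~\ref{lem:slice}, $\Gamma$ therefore has an open subset $U_1\times M^\circ\times\bA^1$ containing $(p,\bar p)$, whose central fibre is open in $Z_\nu$. This proves the first sentence.

Both line bundles are trivial over $s\ne0$, because $\Gr^\la$ and $\Gr^\mu$ have index $h$. A trivialization is unique up to a scalar and a power of $s$, so it is a $\bT$-eigenvector. The bundle $\cO(Z_\nu)$ has weight $-\delta$ at $(p,\bar p)$. Hence the orders of vanishing along the $Z_\nu$ can be read off, up to a common constant, from the weights at these points. By Lemma~\ref{lem:slice} and (\ref{eq:tangent}), those weights are $-d_\nu\delta$ and $(1-h(\nu_1,\nu_2))\delta$.
\end{proof}

For a Weil divisor $C$ supported on $s=0$, let $\cO_\Gamma(C)\subset\cO_\Gamma[s^{-1}]$ be the sheaf of functions $g$ with $\operatorname{div}(g)+C\ge0$. It is coherent and flat over $\bA^1$.

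\subsection{The kernels}\label{sec:kernels}

\begin{defn}\label{def:crossing}
For $m=\kappa(\la)-\kappa(\mu)\pm1$, the \textit{crossing kernel} is
\[
\cT^\pm=q^{m(\la,\mu)}\;\cO_\Gamma\Bigl(\sum_\nu\frac{d_\nu+mj_\nu}{2}\,Z_\nu\Bigr)\Big|_{s=0}.
\]
\end{defn}

We show in Proposition~\ref{prop:main} that the coefficients are integers. The sheaf $\cT^\pm$ on $X\times_\Gr X'$ is equivariant for $\Gad[[t]]\rtimes\bC^\times$. Its twisted product with the diagonals of the other factors is a kernel $\cT_i^\pm$ exchanging $\la_i$ and $\la_{i+1}$ in any sequence $\ul$. This kernel is supported where $x_j=x_j'$ for all $j\ne i$.

\begin{eg}
For $\fsl(2)$, the kernel $\cT^-$ is the structure sheaf of the central fibre of $\Gamma$, up to a power of $q$. For $E_7$, the pairs $(d_\nu,j_\nu)$ are $(0,0)$, $(1,1)$, $(10,2)$ and $(27,3)$. The coefficients are then $0,1,6,15$ for $\cT^+$ and $0,0,4,12$ for $\cT^-$.
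\end{eg}

Suppose next that $(\la_i,\la_{i+1})=(\la,\la^*)$. The subvariety $R=\{x_{i-1}=x_{i+1}\}$ of $X_\ul$ is a $\Gr^\la$-bundle over the convolution variety with these two weights omitted.

\begin{defn}
Put $b=\kappa(\la^*)(\la,\la)$ and $c=\frac12(\kappa(\la)-\kappa(\la^*))$. The \textit{cup} and \textit{cap kernels}, which create and remove the pair $(\la,\la^*)$, are
\[
\cC_i^\cup=q^{-b}\,\cO_R\otimes\cL_i^{-h/2+c},\qquad
\cC_i^\cap=q^{\,b-n_\la}\,\cO_R\otimes\cL_i^{-h/2-c}.
\]
\end{defn}

The exponents of $\cL_i$ are integers by (\ref{eq:parity}).

Read a diagram $\tau$ of an oriented tangle from bottom to top, with the blackboard framing. A strand of colour $\la$ receives the label $\la$ where it points up and $\la^*$ where it points down. Assign $\cT_i^+$ to a crossing whose overstrand starts at the bottom left, and $\cT_i^-$ to the other crossing. Let $\cK_\tau$ be the convolution of the kernels of the crossings, cups and caps. It defines a functor $\Psi(\tau)$ on the $\bT$-equivariant derived categories, and also on the $\bC^\times$-equivariant ones.

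\subsection{Main results}\label{sec:main}
Let $V_\la$ be the minuscule representation of $U_q(\fg)$, taken as the free $A$-module on its standard weight basis. Put $V_\ul=\bigotimes V_{\la_i}$.

\begin{thm}\label{thm:main}
Let $\tau$ be a tangle diagram with minuscule colours.
\begin{enumerate}[wide,labelindent=0pt,label=\textup{(\arabic*)}]
\item The isomorphism class of $\cK_\tau$ depends only on the framed oriented tangle. A positive curl on a strand of colour $\la$ acts by $q^{(\la,\la+2\rho)}[n_\la]$.
\item There are isomorphisms $\KK_{\bC^\times}(X_\ul)\cong V_\ul$, independent of $\tau$, under which $[\Psi(\tau)]=\pm\RT(\tau)$.
\end{enumerate}
\end{thm}

The sign arises because a circle of colour $\la$ takes the value $(-1)^{n_\la}\dim_qV_\la$. We record two consequences. The first is the case of empty boundary, where $X_\ul$ is a point.

\begin{cor}
For a framed link $\tau$ with minuscule colours, the cohomology of $\cK_\tau$ is a finite-dimensional bigraded isotopy invariant. Its graded Euler characteristic is $\pm\RT(\tau)$.
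\end{cor}

\begin{cor}\label{cor:affine}
The kernels $\cT_i^\pm$ induce equivalences and satisfy the braid relations. Moreover $\cT_i^+*\cL_i*\cT_i^+\cong\cL_{i+1}$, and $\cL_j$ commutes with $\cT_i^+$ for $j\ne i,i+1$. Thus the coloured affine braid groupoid acts on the categories $\Db_\bT(X_\ul)$.
\end{cor}

Here actions are understood up to isomorphism of functors. The relations involving line bundles are proved at the end of \S\ref{sec:stacks}.

\begin{rmk}
With the standard correspondences, the simply-laced hypothesis cannot be dropped. The four-dimensional representation of $\mathfrak{sp}(4)$ corresponds to the orbit $Q^3$. If the cup is a line bundle on $R=Q^3$ and the cap is a shift of its adjoint, then the unknot has the Euler characteristic of $\bigoplus H^i(Q^3,\Omega^i)$, whose four exponents are equally spaced. The quantum dimension is $q^4+q^2+q^{-2}+q^{-4}$.
\end{rmk}

\subsection{Grade restriction rules}\label{sec:rule}
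Fix an order. For $\nu\in W\la$, put
\[
\psi(\nu)=-\tfrac14\sum_{\alpha>0}(\alpha,\nu)^2\alpha+\tfrac12\kappa(\la)\nu\in\Lambda_\bQ .
\]
A vector $\theta\in\bQ^r$ assigns a \textit{height} to each strand of $X=X_\ul$. For a fixed point $p$, define
\begin{align*}
\psi_\theta(p)&=\sum_i\bigl(\psi(\nu_i)+\theta_i\nu_i\bigr)=-\tfrac14|T_pX|+\sum_i\bigl(\theta_i+\tfrac12\kappa(\la_i)\bigr)\nu_i,\\
\phi(p)&=2\sum_i\bigl(\psi(\nu_i),\nu_{<i}\bigr).
\end{align*}
Let $X'$ be another convolution variety and $\cK\in\Db_\bT(X\times X')$. Its \textit{matrix coefficients} are
\[
\cK_{p'p}=\loc_{(p,p')}\cK\otimes(\loc_p\cO_X)^{-1}=\cK|_{(p,p')}\otimes\loc_{p'}\cO_{X'} .
\]

\begin{defn}
The kernel $\cK$ satisfies the \textit{grade restriction rule} for heights $(\theta,\theta')$ if
\[
\cK_{p'p}\le\psi_{\theta'}(p')-\psi_\theta(p)
\]
for every order and all $p,p'$. Its \textit{leading terms} are then the complexes of $\bC^\times$-modules
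\[
\gr_{p'p}\cK=q^{\phi(p)-\phi(p')}\,(\cK_{p'p})_{\psi_{\theta'}(p')-\psi_\theta(p)} .
\]
\end{defn}

The diagonal satisfies the rule for $(\theta,\theta)$, and its leading terms form the identity matrix.

\begin{lem}\label{lem:comp}
If $\cK$ and $\cK'$ satisfy the rule for $(\theta,\theta')$ and $(\theta',\theta'')$, then $\cK'*\cK$ satisfies it for $(\theta,\theta'')$. The complex $\gr_{p''p}(\cK'*\cK)$ has a filtration with pieces $\gr_{p''p'}\cK'\otimes\gr_{p'p}\cK$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:loc} to $(\cK'*\cK)|_{(p,p'')}=R\Gamma(X',\cK|_{p\times X'}\otimes\cK'|_{X'\times p''})$.
\end{proof}

The next proposition is proved in \S\ref{sec:log}. At a crossing, each strand keeps its height.

\begin{prop}\label{prop:main}
The coefficients in Definition~\ref{def:crossing} are integers, and $\cT^\pm$ is a Cohen--Macaulay sheaf. It satisfies the grade restriction rule for $((\theta_1,\theta_2),(\theta_2,\theta_1))$ whenever $0\le\pm(\theta_1-\theta_2)\le1$.
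\end{prop}

Let $n_\nu^\pm$ be the numbers of positive and negative roots in $\Phi_\nu$, so that $n^+_\nu-n^-_\nu=2(\rho_\gamma,\nu)$.

\begin{lem}\label{lem:leading}
The elementary kernels have the following leading terms.
\begin{enumerate}[wide,labelindent=0pt,label=\textup{(\arabic*)}]
\item Cups and caps satisfy the rule when their two ends have equal heights. Their leading terms vanish except at the points $(\nu,-\nu)$, where
\[
\gr\cC^\cup=q^{(\rho_\gamma,\nu)}[-n_\nu^-],\qquad\gr\cC^\cap=q^{(\rho_\gamma,\nu)}[n_\nu^+].
\]
\item We have $\gr_{\bar pp}\cT^\pm=q^{\pm(\nu_1,\nu_2)}$. If $0<\pm(\theta_1-\theta_2)<1$, all other leading terms vanish. If $\theta_1=\theta_2$, then $\gr_{p'p}\cT^\pm=0$ unless $\pm(\nu_1'-\nu_1)\ge0$.
\item In these cases, adding vertical strands of any heights preserves the rule and tensors the matrix of leading terms with an identity matrix.
\end{enumerate}
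\end{lem}

\begin{proof}
(1) At $p=(\nu,-\nu)$, the tangent and normal weights of $R$ are $\alpha$ and $-\alpha-\delta$, for $\alpha\in\Phi_\nu$. The top weight space of the matrix coefficient of $\cO_R$ is a line. For the cup it has weight $\sum_{\alpha<0}\alpha$ and degree $n_\nu^-$. For the cap it has weight $\sum_{\alpha>0}(\alpha+\delta)$ and degree $-n^+_\nu$. Both sums are over $\Phi_\nu$. Since $\sum_{\Phi_\nu}\alpha=h\nu$, the powers of $\cL_1$ change these $T$-weights to $\psi_\theta(p)$ and $-\psi_\theta(p)$. The powers of $q$ follow from $\phi(p)=-(\rho_\gamma,\nu)-b$.

(2) For $p,p'$ over $t^\nu$, put $\ell_p=\dim T_p^-F$ and $\ell_{p'}=\dim T_{p'}^-F'$. The weights of $T_pF$ are $\Phi_{\nu_1}\cap\Phi_{-\nu_2}$, so the definition of $\phi$ gives
\begin{equation}\label{eq:phi}
\phi(p)-\phi(p')=\ell_p-\ell_{p'}+(\kappa(\mu)-\kappa(\la))(\nu_1,\nu_2).
\end{equation}
Near $(p,\bar p)$, the kernel is $q^{m(\nu_1,\nu_2)-d_\nu}\cO_{U_1\times M^\circ}$. The tangent space of $U_1\times M^\circ$ differs from that of $X$ only in having $T_{\bar p}F'$ in place of $q^{-2}T_{\bar p}F'$. This contributes $q^{2\ell_{\bar p}}$, in degree zero. As $\ell_p+\ell_{\bar p}=d_\nu$, the first claim follows.

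The bound in the rule is $\psi_0(p')-\psi_0(p)+(\theta_1-\theta_2)(\nu_1'-\nu_1)$, and it holds on a whole interval of values of $\theta_1-\theta_2$. If $\nu_1'\ne\nu_1$, it can be attained only at the end of the interval where it is smallest. This gives the other claims.

(3) Near a fixed point, the added strands contribute the same smooth factor to the kernel and to $X$, and this cancels in $\cK_{p'p}$. The strands on the left also translate the kernel by $t^{\nu_{<i}}$, which replaces a weight $\chi$ by $\chi+(\chi,\nu_{<i})\delta$. Every nonzero leading term above has $\chi=\psi_0(p')-\psi_0(p)$. The change is therefore cancelled by the change in $\phi(p)-\phi(p')$.
\end{proof}

\subsection{Extension to stacks}\label{sec:stacks}
On $X\times X'$, the rule is too weak to control morphisms of kernels, because the tangent spaces are not self-dual. We correct this by changing the ambient space.

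Let $\cB$ be the smooth stack of $\Gad$-bundles on $\bP^1$ with a trivialization of the fibre at $\infty$. A convolution variety $X$ maps to $\cB$ through $\Gr$. The map is smooth, since $\fg[[t]]$ acts on $X$ and surjects onto
\[
H^1(\bP^1,\operatorname{ad}(-\infty))=\fg((t))\big/\bigl(t^{-1}\fg[t^{-1}]+\operatorname{Ad}_g\fg[[t]]\bigr)
\]
at any point $g$ of $\Gr$. The diagonal of $\cB$ is affine. Hence
\[
\fX=X\times_\cB X'
\]
is a smooth quasi-projective $\bT$-scheme, affine over $X\times X'$. It contains the projective scheme $Z=X\times_\Gr X'$ as a closed subscheme.

A \textit{relative kernel} is an object of $\Db_\bT(\fX)$ with support in $Z$. Relative kernels are convolved on $X\times_\cB X'\times_\cB X''$. By smooth base change, pushforward to $X\times X'$ respects convolution. The elementary kernels are sheaves on $Z$, so every $\cK_\tau$ is the pushforward of a relative kernel. The rule and the leading terms of a relative kernel are those of its pushforward. By the remark after Lemma~\ref{lem:loc}, they can be computed on $\fX$.

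At the image of $t^\nu$, the tangent complex of $\cB$ has $T$-character $\sum_\alpha(\alpha,\nu)e^\alpha$. By (\ref{eq:tangent}), this equals $T_pX-T_p^*X$ for any $p$ over $t^\nu$. For a fixed point $z=(p,p')$ of $Z$, we conclude that
\begin{equation}\label{eq:selfdual}
T_z\fX\cong T_p^*X\oplus T_{p'}X'\cong T_z^*\fX
\end{equation}
as $T$-modules. In particular, $z$ is isolated in $\fX^T$.

\begin{thm}\label{thm:unique}
Let $\cK_1,\cK_2$ be relative kernels satisfying the grade restriction rule for the same heights. Suppose that their leading terms are isomorphic for an order $\gamma$ and for $-\gamma$. Suppose also that
\[
H=\bigoplus_{p,p'}\Hom^\bullet\bigl(\gr^{-\gamma}_{p'p}\cK_1,\ \gr^{\gamma}_{p'p}\cK_1\bigr)\bigl[-\dim T_p^-X-\dim T_{p'}^-X'\bigr]
\]
lies in even degrees and that $\dim H^0=1$. Then $\cK_1\cong\cK_2$.
\end{thm}

\begin{proof}
Let $a,b\in\{1,2\}$. At $z=(p,p')$ we have
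\[
\loc_z^\gamma(\cK_a^\vee\otimes\cK_b)=\Hom^\bullet\bigl(\loc_z^{-\gamma}\cK_a,\ \loc_z^\gamma\cK_b\bigr)\otimes\det T_z^+\fX\,[-\dim T_z^+\fX].
\]
Use the rule for $\cK_b$ and $\gamma$, and for $\cK_a$ and $-\gamma$. Since $\psi^\gamma_\theta(p)-\psi_\theta^{-\gamma}(p)=-\frac12|T_pX|$, the weights of the first factor are at most
\[
\tfrac12|T_pX|-\tfrac12|T_{p'}X'|+\det T^-_pX-\det T_p^+X=-\tfrac12|T_pX|-\tfrac12|T_{p'}X'| .
\]
By (\ref{eq:selfdual}), this is $-\det T_z^+\fX$. So $\loc_z^\gamma(\cK_a^\vee\otimes\cK_b)\le0$. Also $\dim T_z^+\fX=\dim T_p^+X+\dim T_{p'}^-X'$. It follows that the weight zero part is the $(p,p')$-summand of $H$, up to a power of $q$ that is independent of $a$ and $b$.

By Lemma~\ref{lem:loc}, these summands are the pieces of a filtration of $R\Hom_\fX(\cK_a,\cK_b)^T$. They lie in even degrees, so all connecting maps vanish. Let $z$ be the one point that contributes to $H^0$. We obtain isomorphisms of lines
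\begin{equation}\label{eq:line}
\Hom(\cK_a,\cK_b)^T\cong\Hom\bigl(\gr_z^{-\gamma}\cK_a,\ q^e\gr_z^\gamma\cK_b[-k]\bigr),
\end{equation}
natural in $\cK_b$, with $e$ and $k$ independent of $a,b$. The line with $a=b$ contains the identity. Hence $\bC^\times$ acts trivially on all four lines.

Choose a nonzero $\varphi\in\Hom(\cK_1,\cK_2)^T$. As the right side of (\ref{eq:line}) is a line, it involves a single cohomology group of $\gr_z^\gamma\cK_b$. This group has dimension one, and its degree is independent of $a,b$. Since $\varphi\circ\mathrm{id}\ne0$, naturality for $a=1$ shows that $\varphi$ is an isomorphism on this group. Naturality for $a=2$ then gives $\varphi'$ with $\varphi\varphi'=\mathrm{id}$. Finally, $\varphi'\varphi$ is a nonzero idempotent in $\Hom(\cK_1,\cK_1)^T=\bC$, so it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)}]
Two diagrams represent the same framed tangle if and only if they are related by the following moves, with all orientations and with any vertical strands added \cite[Chapter~I]{Tur}:
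\begin{enumerate}[label=(\alph*)]
\item exchanging the levels of two disjoint elementary pieces;
\item straightening a zigzag;
\item sliding a crossing from one leg of a cup or cap to the other;
\item the second and third Reidemeister moves;
\item cancelling a positive curl against a negative one.
\end{enumerate}

In moves (a)--(d), neither side has a closed component or a self-crossing. We can give the arcs distinct rational heights in $[0,1)$, the same on both sides, so that the higher arc is the overstrand at every crossing. By Proposition~\ref{prop:main} and Lemmas~\ref{lem:comp} and~\ref{lem:leading}, both sides satisfy the rule.

Call a \textit{state} a choice of weight on each arc, changing sign at cups and caps. A state is determined by its boundary values $(p,p')$. The leading term at such a pair is a line, the product of the monomials in Lemma~\ref{lem:leading}. All other leading terms vanish. The products agree on the two sides of each move:
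\begin{itemize}
\item in (a) and in the third Reidemeister move, the factors are the same;
\item in (b), they cancel because $n^-_{-\nu}=n^+_\nu$;
\item in (c), we have $q^{\pm(\nu,\eta)}=q^{\mp(-\nu,\eta)}$, where $\eta$ is the weight on the other arc;
\item in the second Reidemeister move, $q^{(\nu_1,\nu_2)}q^{-(\nu_1,\nu_2)}=1$.
\end{itemize}
To compute $H$, use a side on which each arc has at most one critical point. Crossings do not affect cohomological degrees. A vertical arc of weight $\nu$ contributes $2n_\nu^-$ to the degree. A cup or cap with weights $(\nu,-\nu)$ contributes $(n^-_\nu-n^+_\nu)+n_\la=2n_\nu^-$. So $H$ is even. Exactly one weight in each minuscule orbit has $n_\nu^-=0$, so $\dim H^0=1$. Theorem~\ref{thm:unique} now proves (a)--(d).

Let $\cK$ be the kernel of a curl. By the Whitney trick, which uses only (a)--(d), it is invertible. It is also supported on the diagonal. Indeed, the cup repeats one of the points $x_j$, the crossing moves only one of the two copies, and the cap forces the copies to agree again. Therefore $\cK$ takes each skyscraper sheaf to a shift of itself, and it is a shifted line bundle on the diagonal \cite[Lemma~4.5, Corollaries~5.23 and~6.14]{Huy}.

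With all heights zero, $\cK$ satisfies the rule. The weights of the line bundle are thus $\le0$ for every order, so they vanish. The line bundle then has degree zero on all $T$-stable curves, and is trivial up to a power of $q$. Hence $\cK$ is a grading shift, which can be read off from any one diagonal leading term.

Take a positive curl to the right of a strand labelled $\la$, and let $\nu\in W\la$ be maximal. The cup creates a pair $(\eta,-\eta)$, and the crossing must take $(\nu,\eta)$ to $(\nu,\eta)$. By Lemma~\ref{lem:leading}(2) this requires $\eta\ge\nu$, so $\eta=\nu$. The leading term is
\[
q^{(\rho_\gamma,\nu)}\cdot q^{(\nu,\nu)}\cdot q^{(\rho_\gamma,\nu)}[n_\la]=q^{(\la,\la+2\rho)}[n_\la].
\]
For a positive curl on the left, take $\nu$ minimal; the result is the same. For the negative curls, take the opposite extremes; the result is the inverse. These shifts are unchanged by $\la\mapsto\la^*$, and (e) follows.
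\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
As a kernel on the diagonal, $\cL_j$ satisfies the rule if the height of the $j$th strand is raised by one. Its leading term at $p$ is $q^{2(\nu_j,\nu_{<j})}$. In $\cT_i^+*\cL_i*\cT^+_i$, give the strands in positions $i,i+1$ the successive heights
\[
(\tfrac12,0),\qquad(0,\tfrac12),\qquad(1,\tfrac12),\qquad(\tfrac12,1).
\]
The leading terms are diagonal and equal to $q^{2(\nu_i,\nu_{i+1})+2(\nu_{i+1},\nu_{<i})}$, which are those of $\cL_{i+1}$. Theorem~\ref{thm:unique} applies, with the same degrees in $H$ as for the identity tangle. The commutation relation is proved in the same way.
\end{proof}

\subsection{The crossing as a logarithmic Koszul complex}\label{sec:log}
We now prove Proposition~\ref{prop:main}. The charts (\ref{eq:chart}) meet every orbit and contain all the fixed points, so we may work in one of them. There $\Gamma=U_1\times\Gamma_S$, with $\Gamma_S$ closed in
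\[
E=\wt S\times_{\bA^1}\wt S' .
\]
Put $d=d_\nu$. If $d=0$, then $\Gamma_S=\bA^1$ and there is nothing to prove. Assume $d>0$.

The complement $\Theta=M\smallsetminus M^\circ$ restricts to a Schubert divisor on each factor. It is the zero locus of an $L$-invariant section $f$ of a line bundle $\cO(\Theta)$, isomorphic to $\cL_1\otimes\cL_1'$ up to a character. Throughout this subsection, $z=(p,p')$ is any fixed point of $M$. Then
\begin{equation}\label{eq:theta}
\cO(\Theta)|_z\ \text{has weight}\ \nu_1-\nu_1',\qquad\omega_M\cong\cO(-h_F\Theta).
\end{equation}

By Lemma~\ref{lem:slice}, $\wt S$ and $\wt S'$ are the standard families of twisted cotangent bundles of $F$ and $F'$. After reversing the sign of the cotangent vectors on one factor, $E$ is the bundle of $s$-connections $\nabla$ on $\cO(\Theta)$, with moment map $\xi-\xi'$. It has dimension $4d+1$ and trivial canonical bundle, and its central fibre is $T^*M$.

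Choose a projective $L$-equivariant log resolution $\pi:Y\to M$ of $\Theta$ that is an isomorphism over $M^\circ$. Let $D=\sum D_i$ be the reduced preimage of $\Theta$. Since $M^\circ$ is a symmetric space, $Y$ is spherical. It therefore has finitely many $L$-orbits, and finitely many $T$-fixed points.

On $Y\times_ME$, the expression $\nabla f/f$ is a regular section of $\Omega^1_Y(\log D)$. Let
\[
\mathrm{Kos}=\textstyle\bigwedge^\bullet\bigl(q^2\,T_Y(-\log D)\bigr)
\]
be its Koszul complex, in degrees $[-2d,0]$. For an integral divisor $B$ supported on $D$, put
\[
\wt\cP_B=\pi_*\bigl(\mathrm{Kos}\otimes\omega_{Y/M}(B)\bigr)\in\Db_\bT(E),\qquad\cP_B=\wt\cP_B|_{s=0}\in\Db_\bT(T^*M).
\]
The vector fields of $\fl$ are logarithmic. As $f$ is invariant, their contraction with $\nabla f/f$ is the moment map. So $\wt\cP_B$ is supported on $\{\xi=\xi'\}$. For $s\ne0$ this locus lies over $M^\circ$, and for $s=0$ it is a Steinberg variety of dimension $2d$. Over $M^\circ$ we have $\wt\cP_B=\cO_{\Gamma_S}$.

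\begin{lem}\label{lem:bound}
Let $a\in\bQ$ and suppose that $0\le B-a\pi^*\Theta\le D$. Then, for every order,
\[
\loc_z\cP_B\le\det T_z^-M+a(\nu_1-\nu_1').
\]
\end{lem}

\begin{proof}
Let $y\in Y^T$ lie over $z$. Let $u_1,\dots,u_k$ be the normal weights of the components $D_i$ through $y$, and let $w_j$ be the other tangent weights. Then $T_Y(-\log D)|_y$ has the weights $w_j$, and the weight zero with multiplicity $k$. Write $B-a\pi^*\Theta=\sum\epsilon_iD_i$, with $0\le\epsilon_i\le1$. On $Y\times_MT^*M$, the top weight of $\loc_y(\mathrm{Kos}\otimes\omega_{Y/M}(B))$ is
\begin{align}
&\sum_{w_j>0}w_j+(\det T_zM-\det T_yY)+\Bigl(a(\nu_1-\nu_1')+\sum\epsilon_iu_i\Bigr)+(\det T_y^-Y-\det T_z^+M)\notag\\
&\qquad=\det T_z^-M+a(\nu_1-\nu_1')+\sum_{u_i<0}\epsilon_iu_i-\sum_{u_i>0}(1-\epsilon_i)u_i .\label{eq:top}
\end{align}
The last two terms contribute a weight $\le0$. Now apply Lemma~\ref{lem:loc}.
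\end{proof}

\begin{lem}\label{lem:nojump}
There is an isomorphism $\wt\cP_{D-\pi^*\Theta}\cong\wt\cP_0$.
\end{lem}

\begin{proof}
As $a$ increases through $(-1,0)$, the divisor $B(a)=\lceil a\pi^*\Theta\rceil$ increases from $D-\pi^*\Theta$ to $0$, with finitely many rational jumps. Fix a jump $a$, and let $\cN$ be the cone of $\cP_{B(a)}\to\cP_{B(a+\varepsilon)}$. Loop rotation contracts $E$ onto $M$, so every nonempty closed $\bT$-stable subset of $E$ contains a fixed point. It thus suffices to show that $\cN|_z=0$ for all $z$.

Both divisors satisfy the hypothesis of Lemma~\ref{lem:bound} for $a$, so $\cN$ obeys its bound. We claim that the bound is strict. If $\nu_1=\nu_1'$, then $z\in M^\circ$ and $\cN|_z=0$. Otherwise $a(\nu_1-\nu_1')\notin Q$, because $\nu_1+a(\nu_1-\nu_1')$ lies strictly between $\nu_1$ and $\nu_1'$ and so is shorter than $\la$. All weights of $\cN|_z$ lie in $Q$, since the centre of $G$ acts trivially. This proves the claim.

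Put $c=a+h_F/2$. By (\ref{eq:theta}), the strict bounds for $\gamma$ and $-\gamma$ say that every weight $\chi$ of $\cN|_z$ satisfies
\begin{equation}\label{eq:strict}
-\tfrac12|T_zM|<\chi-c(\nu_1-\nu_1')<\tfrac12|T_zM| .
\end{equation}
Regard $\cN$ as the kernel of a functor $\mathsf N$ from $T^*F$ to $T^*F'$. Its support is proper over both factors, so the right adjoint $\mathsf N^*$ has kernel $\cN^\vee$, up to grading shifts. This kernel satisfies (\ref{eq:strict}) with the two factors exchanged.

Let $\cF$ be a complex with proper support on $T^*F$. Define its \textit{level} as the maximum of
\[
\gamma\bigl(\chi+\tfrac12|T_pF|+c\nu_1\bigr)
\]
over the fixed points $p$, the weights $\chi$ of $\loc_p\cF$, and a fixed pair of opposite orders $\gamma$. Make the same definition on $T^*F'$, using $\nu_1'$. By (\ref{eq:strict}) and Lemma~\ref{lem:loc}, both $\mathsf N$ and $\mathsf N^*$ lower the level by at least a fixed positive amount. The levels of nonzero complexes are bounded below, since two opposite orders are used. So $(\mathsf N^*\mathsf N)^n\cO_p=0$ for large $n$.

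By adjunction, $\mathsf N^*\mathsf N\cF=0$ implies $\mathsf N\cF=0$, and $\mathsf N\mathsf N^*\cF'=0$ implies $\mathsf N^*\cF'=0$. Hence $\mathsf N\cO_p=0$ for every $p$, as required.
\end{proof}

\begin{lem}\label{lem:CM}
The complex $\wt\cP_0$ is a Cohen--Macaulay sheaf of codimension $2d$. Up to a power of $q$,
\begin{equation}\label{eq:dual}
\wt\cP_0^\vee[2d]\cong\wt\cP_0\bigl((1-h_F)\Theta\bigr).
\end{equation}
\end{lem}

\begin{proof}
Ignoring powers of $q$, we have $\mathrm{Kos}^\vee[2d]\cong\mathrm{Kos}\otimes\omega_Y(D)$. Grothendieck duality gives $\wt\cP_0^\vee[2d]\cong\wt\cP_D\otimes\omega_M$. Now (\ref{eq:dual}) follows from Lemma~\ref{lem:nojump} and (\ref{eq:theta}).

Up to a line bundle from $M$, the term of $\mathrm{Kos}\otimes\omega_{Y/M}$ in degree $-i$ is the pullback of $\Omega_Y^{2d-i}(\log D)(-D)$. Steenbrink's vanishing theorem \cite[Theorem~2]{Ste} states that
\[
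R^j\pi_*\,\Omega^l_Y(\log D)(-D)=0\qquad\text{for } j+l>\dim Y .
\]
Hence $\wt\cP_0$ lies in degrees $\le0$. Its support has codimension $2d$, so $\wt\cP_0^\vee[2d]$ lies in degrees $\ge0$. By (\ref{eq:dual}), both are sheaves.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:CM}, $\wt\cP_0$ has no $s$-torsion. It is therefore a subsheaf of $\cO_{\Gamma_S}[s^{-1}]$, and it satisfies Serre's condition $S_2$. As $\Gamma_S$ is regular in codimension one, $\wt\cP_0=\cO_{\Gamma_S}(C)$ for an integral divisor $C$ supported on $s=0$. On the regular locus, (\ref{eq:dual}) reads
\[
\cO(2C)\cong\omega_{\Gamma_S}\bigl((h_F-1)\Theta\bigr).
\]
The units on $M^\circ\times(\bA^1\smallsetminus0)$ are the scalar multiples of powers of $s$. So two linearly equivalent divisors supported on $s=0$ differ by a multiple of $\operatorname{div}(s)$. The bundle $\omega_{\wt X}$ is trivial on the slice. Lemma~\ref{lem:graph} now gives
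\[
\Theta|_{\Gamma_S}\equiv-\sum_\eta j_\eta Z_\eta,\qquad
C\equiv\sum_\eta\frac{d_\eta+(1-h_F)j_\eta}{2}\,Z_\eta
\]
modulo rational multiples of $\operatorname{div}(s)$, where the sums run over the components meeting the chart. One of these is $Z_{\la+\mu}$, for which $d_\eta=j_\eta=0$. The multiples are therefore integers.

By (\ref{eq:parity}), we can write $m=1-h_F-2l$ with $l\in\bZ$. The divisor of Definition~\ref{def:crossing} is then $C+l\Theta$, up to an integer multiple of $\operatorname{div}(s)$. So it is integral, and on the chart
\begin{equation}\label{eq:local}
\cT^\pm\cong\cO_{U_1}\boxtimes\cP_0(l\Theta)
\end{equation}
up to a power of $q$. In particular, $\cT^\pm$ is Cohen--Macaulay.

By Lemma~\ref{lem:nojump}, $\cP_0(l\Theta)\cong\cP_B$ both for $B=l\pi^*\Theta$ and for $B=D+(l-1)\pi^*\Theta$. The bound of Lemma~\ref{lem:bound} thus holds for $a=l$ and $a=l-1$, and hence for all $a\in[l-1,l]$. The weight of $\loc_p\cO_{T^*F}$ is $-|T_pF|$. Using (\ref{eq:theta}), we find
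\[
\cT^\pm_{p'p}\le\tfrac12|T_pF|-\tfrac12|T_{p'}F'|-\bigl(a+\tfrac12h_F\bigr)(\nu_1'-\nu_1).
\]
The rule asks for this inequality with $\theta_1-\theta_2+\frac12(\kappa(\la)-\kappa(\mu))$ in place of $-(a+\frac12h_F)$. The latter number ranges over $[\frac{m-1}2,\frac{m+1}2]$, which is the condition $0\le\pm(\theta_1-\theta_2)\le1$.
\end{proof}

\subsection{Leading terms as $R$-matrices}\label{sec:R}
From now on all heights are zero, and we fix an order with $\rho_\gamma=\rho$. Every $\cK_\tau$ satisfies the rule. Let $[\gr\cK_\tau]$ be the matrix of graded Euler characteristics of its leading terms. By Lemma~\ref{lem:comp}, these matrices multiply under composition. We first show that they compute the action on Grothendieck groups, using a stable basis in the sense of \cite{Oko}.

\begin{lem}\label{lem:basis}
Each $\KK_{\bC^\times}(X_\ul)$ has an $A$-basis $\{\zeta_p\}$, indexed by the fixed points, in which every $\Psi(\tau)$ has the matrix $[\gr\cK_\tau]$.
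\end{lem}

\begin{proof}
Fix representatives $u$ of $\Lambda_\bQ/\Lambda$. Let $\KK_u\subset\KK_\bT(X)$ consist of the classes $\zeta$ such that, for all $p$, the weights of $\zeta|_p$ lie in
\[
[\beta_p,\ \beta_p-\det T_p^-X],\qquad\beta_p=\psi_0(p)+u .
\]
Define the $p$th coordinate of $\zeta$ as $q^{-\phi(p)}$ times the coefficient of $e^{\beta_p}$ in $\loc_p\zeta$.

The structure sheaves of the closures of the attracting cells form a basis of $\KK_\bT(X)$. Its matrix of restrictions to the fixed points is triangular. The diagonal entries are $\prod(1-e^{-v})$, over the weights $v$ of $T_p^-X$. The extreme terms of this product have $T$-weights $0$ and $-\det T_p^-X$, and their coefficients are units. No nonzero multiple of it fits in a half-open interval of this length. So an element of $\KK_u$ is determined by its coordinates.

Given $p$, take the $u$ for which $\beta_p\in\Lambda$. Start with $e^{\beta_p}$ times the $p$th basis element, and divide with remainder at each subsequent fixed point. After scaling by a unit, we obtain a class $\zeta_p\in\KK_u$ with $p$th coordinate $1$ and all other coordinates $0$. By triangularity, the $\zeta_p$ form a basis of $\KK_\bT(X)$. Since $X$ is cellular, their images form a basis of $\KK_{\bC^\times}(X)$.

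Expand the localization formula for $(\Psi(\tau)\zeta)|_{p'}$ in decreasing weights. The rule for $\gamma$ shows that $\Psi(\tau)$ preserves the upper bounds and acts on coordinates by $[\gr\cK_\tau]$. The lower bound can be written as
\[
\loc^{-\gamma}_p\zeta\ge\psi_0^{-\gamma}(p)+u+\tfrac12\det T_pX .
\]
The term $\det T_pX=h\sum\nu_i$ depends only on the image of $p$ in $\Gr$, and $\cK_\tau$ is supported on the fibre product over $\Gr$. So the rule for $-\gamma$ shows that the lower bounds are preserved as well. Hence $\Psi(\tau)\zeta_p=\sum_{p'}[\gr_{p'p}\cK_\tau]\,\zeta_{p'}$.
\end{proof}

The module $V_\la$ has a basis $v_\nu$, $\nu\in W\la$, with
\[
\mathsf E_iv_\nu=v_{\nu+\alpha_i},\qquad\mathsf F_iv_\nu=v_{\nu-\alpha_i},\qquad\mathsf K_iv_\nu=q^{(\alpha_i,\nu)}v_\nu,
\]
where $v_\eta=0$ for $\eta\notin W\la$ \cite[\S5A.1]{Jan}. We use the coproduct
\[
\Delta\mathsf E_i=\mathsf E_i\otimes\mathsf K_i+1\otimes\mathsf E_i,\qquad\Delta\mathsf F_i=\mathsf F_i\otimes1+\mathsf K_i^{-1}\otimes\mathsf F_i,
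\]
and identify $\zeta_p$ with $v_p=v_{\nu_1}\otimes\dots\otimes v_{\nu_r}$. The braiding $\check R:V_\la\otimes V_\mu\to V_\mu\otimes V_\la$ is $U_q(\fg)$-linear. It sends $v_p$ to $q^{(\nu_1,\nu_2)}v_{\bar p}$ plus terms with $\nu_1'>\nu_1$ \cite[\S8.3]{CP}.

\begin{lem}\label{lem:R}
We have $[\gr\cT^+]=\check R$.
\end{lem}

\begin{proof}
Both maps preserve the total weight $\nu$, so we work in one chart. For $\cT^+$ and equal heights, the relevant bound on (\ref{eq:local}) has $a=l$ and $B=l\pi^*\Theta$. Thus all $\epsilon_i=0$ in (\ref{eq:top}), and a point $y$ contributes exactly when all its $u_i$ are negative. Let $k^\pm$ be the numbers of positive and negative $w_j$, so that $k+k^++k^-=2d$. The contribution of $y$ to the top weight space of $\loc_z\cP_B$ has Euler characteristic
\begin{multline*}
(1-q^2)^k\,(-q^2)^{k^+}\,(-1)^{k+k^-}\,(-q^{-2})^{\dim T_z^+M}\\
=(-q^2)^{\ell_p+\ell_{p'}}\,(q^{-2}-1)^k\,q^{-2k^-}.
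\end{multline*}
The repelling cell of $y$ lies in $D$ unless all $u_i$ are negative. In that case, its part outside $D$ has counting polynomial $(\mathbf q-1)^k\mathbf q^{k^-}$. The cells of the points $y$ over $z$ partition the preimage of $C_p\times C_{p'}$, where $C_p\subset F$ and $C_{p'}\subset F'$ are the orbits of the negative Borel subgroup of $L$. Let $N_{pp'}(\mathbf q)$ be the sum of these polynomials. By spreading out, it counts the opposite pairs in $C_p\times C_{p'}$ over infinitely many finite fields $\mathbb F_{\mathbf q}$.

Dividing by $\loc_p\cO_{T^*F}$ contributes $q^{-2\ell_p}$, up to a factor depending only on $\nu$. With (\ref{eq:phi}), we obtain
\begin{equation}\label{eq:radon}
[\gr_{p'p}\cT^+]=q^{(\nu_1,\nu_2)}(-q)^{d}\,(-q)^{\ell_p+\ell_{p'}}N_{pp'}(q^{-2}).
\end{equation}
The constant is fixed by Lemma~\ref{lem:leading}(2), since $N_{p\bar p}(\mathbf q)=\mathbf q^d$.

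Put $\mathbf q=q^{-2}$ and $e_p=(-q)^{\ell_p}1_{C_p}$. Up to the constant, (\ref{eq:radon}) is the matrix in the bases $e_p,e_{p'}$ of the Radon transform, which sums a function on $F(\mathbb F_{\mathbf q})$ over the points opposite to a given point of $F'$. This transform is $L(\mathbb F_{\mathbf q})$-equivariant. It therefore commutes with the Iwahori--Hecke operators $\mathsf H_i$ on Borel-invariant functions.

Suppose that $\nu$ is dominant, and let $\alpha_i$ be a simple root of $L$. If $(\alpha_i,\nu_1)=1$, then $\mathsf H_i1_{C_p}=1_{C_{s_ip}}$ and $\mathsf H_i1_{C_{s_ip}}=\mathbf q1_{C_p}+(\mathbf q-1)1_{C_{s_ip}}$. So $q^{-1}-q\mathsf H_i$ acts on the pair $e_p,e_{s_ip}$ by
\[
\begin{pmatrix}q^{-1}&1\\1&q\end{pmatrix}.
\]
It kills $e_p$ if $(\alpha_i,\nu_1)=0$. These are also the formulas for $\mathsf F_i\mathsf E_i$ on the $v_p$, and the same holds on $F'$. Hence $[\gr\cT^+]$ commutes with these operators $\mathsf F_i\mathsf E_i$, as does $\check R$. They generate the weight space from the vector $v_p$ with $\nu_1$ maximal. By Lemma~\ref{lem:leading}(2), both maps send that vector to $q^{(\nu_1,\nu_2)}v_{\bar p}$. So they agree on dominant weight spaces.

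Finally, suppose that $(\alpha_i,\nu)=n>0$. The divided power $\mathsf F_i^{(n)}$ sends each $v_p$ of weight $\nu$ to $v_{s_ip}$, so $\check R$ has the same matrix in weights $\nu$ and $s_i\nu$. The same is true of (\ref{eq:radon}), because $s_i$ preserves the signs of the roots orthogonal to $\nu$. Every weight is reached from a dominant one by such steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)}]
By Lemmas~\ref{lem:basis} and~\ref{lem:leading}(3), it suffices to treat the elementary tangles without added strands. Lemma~\ref{lem:R} and the second Reidemeister move deal with the crossings. By Lemma~\ref{lem:leading}(1), the cup and cap act by
\[
1\longmapsto\sum_\nu(-1)^{n_\nu^-}q^{(\rho,\nu)}v_\nu\otimes v_{-\nu},\qquad
v_\nu\otimes v_{-\nu}\longmapsto(-1)^{n_\nu^+}q^{(\rho,\nu)} .
\]
Replacing $\nu$ by $\nu-\alpha_i$ multiplies either coefficient by $-q^{-1}$, which shows that both maps are $U_q(\fg)$-linear. They satisfy the zigzag relations, and their composite is $(-1)^{n_\la}\dim_qV_\la$.

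On a downward strand, identify $V_{\la^*}$ with the dual of $V_\la$ by the cap on $(\la^*,\la)$. This cap and the cup on $(\la,\la^*)$ are then the evaluation and coevaluation of \cite{RT}. The spaces of invariants have rank one, so the other cap and cup are reciprocal multiples of those of \cite{RT}. The value of the circle shows that the multiple is $(-1)^{n_\la}$.
\end{proof}

\end{document}
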